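\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsfonts,amssymb}
\usepackage{fullpage,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}{Example}
\newtheorem{assumption}[thm]{Assumption}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\caA}{\mathcal{A}}
\newcommand{\caE}{\mathcal{E}}
\newcommand{\caG}{\mathcal{G}}
\newcommand{\caH}{\mathcal{H}}
\newcommand{\caL}{\mathcal{L}}
\newcommand{\fF}{\mathfrak{F}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\iu}{\mathrm{i}}
\newcommand{\ep}[1]{\mathrm{e}^{#1}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\dG}{\mathrm{d}\Gamma}
\newcommand{\Tr}{\mathrm{Tr}}
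\newcommand{\Op}{\mathrm{Op}}
\newcommand{\OpW}{\mathrm{Op}^{\mathrm{W}}}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title{Lieb-Robinson bounds in the continuum without ultraviolet cutoff}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider fermions in $\R^\nu$, $\nu\leq3$, in a constant (possibly vanishing) magnetic field, interacting through a smooth, rapidly decaying, superstable pair potential. Neither the kinetic energy nor the interaction is regularized. We prove a Lieb-Robinson bound with a polynomial light cone, uniformly in the number of particles, in all states whose one-particle velocity distribution decays rapidly. As a consequence, these states have a well-defined dynamics in infinite volume. In two dimensions, this covers the interacting Landau Hamiltonian with all its levels.
\end{abstract}

\maketitle

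\section{Introduction}

On a lattice, the locality of the time evolution is expressed by the bound of Lieb and Robinson~\cite{LR}. It yields the dynamics in infinite volume, and it underlies much of the rigorous theory of the interacting quantum Hall effect. Electrons, however, move in the continuum. There, velocities are unbounded, and the Pauli principle allows arbitrarily many particles in a bounded region. Neither the speed of a particle nor the force acting on it has an a priori bound.

Most results avoid this ultraviolet problem by modifying the Hamiltonian. The interaction is cut off at large relative momenta in~\cite{NT}, and it is smeared in~\cite{GNRS,HLS}. Bachmann and De~Nittis~\cite{BDN}, motivated by the Landau Hamiltonian, prove a Lieb-Robinson bound and construct the dynamics for interactions that are polynomials in the creation and annihilation operators of a localized frame, with uniformly summable coefficients. Their hypothesis makes the commutator of the Hamiltonian with each frame operator bounded, which is not the case for a genuine pair potential. The frame approach is continued in~\cite{DN1,DN2} for non-interacting particles.

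Much less is known for the unmodified Hamiltonian. Siebert constructed its dynamics on an extension of the CAR algebra~\cite{Sie1}, and showed that the CAR algebra itself is not invariant~\cite{Sie2}. One is therefore led to bounds that depend on the state. The first such bound was obtained recently by Lemm, Lu and Singh~\cite{LLS}. They consider fermions on a one-dimensional torus with a smooth, non-negative potential of finite range. For states with bounded moments of the local energy and particle number, they bound the anticommutator of two fields at distance $r$ by $C_M\ep{c_M|t|}r^{-M}$. Their light cone is thus exponential, and their argument relies on a form of the Pauli principle that holds in one dimension only.

In this work, we remove the cutoff in all dimensions $\nu\leq3$, and we allow for a constant magnetic field. For smooth, rapidly decaying, superstable potentials, we bound the anticommutator by $C_Mr^{-M}$, for every $M$, in the region $r\geq|t|^p$. The exponent $p$ depends only on the dimension. The only hypothesis on the state concerns its one-particle density matrix, and it holds for every state supported in finitely many Landau levels. We also construct the infinite volume dynamics of such states. To our knowledge, these are the first results of this type for $\nu\geq2$, and the first polynomial light cone in any dimension. We do not obtain an almost linear light cone, and we do not treat Coulomb potentials; see Remark~\ref{rem:optimal}.

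We compare the true dynamics with a frame dynamics of the kind studied in~\cite{BDN}, whose velocity cutoff grows with the distance. Truncations of this type are used for lattice bosons~\cite{KVS} and in~\cite{LLS}. The main task is to show that very fast particles are unlikely to appear. For classical systems, this was done by Fritz and Dobrushin~\cite{FD} in two dimensions, using local conservation of energy. The three-dimensional case is due to Caglioti, Marchioro and Pulvirenti~\cite{CMP}, see also~\cite{CMS}, who average the force along trajectories. We borrow both ideas. Since a quantum system has no trajectories, we implement them through a Lyapunov function for the $N$-particle Husimi measure. The time averages are replaced by two corrector terms, in the spirit of interaction Morawetz estimates~\cite{CKSTT}.

Section~\ref{sec:frames} collects the phase space tools. The Lieb-Robinson bound and the existence of the dynamics are derived in Section~\ref{sec:LRB} from a local approximation theorem. That theorem is proved in Section~\ref{sec:cutoff}, using an estimate on fast particles whose proof occupies Section~\ref{sec:proofs}.

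\section{Localized frames in phase space}\label{sec:frames}

Throughout, $\nu\in\{1,2,3\}$, $\jb{x}=(1+|x|^2)^{1/2}$, and $\Lambda_r$ is the open ball of radius $r$ around the origin. We fix a smooth radial function $0\leq\vartheta\leq1$, equal to $1$ on $\Lambda_1$ and to $0$ outside $\Lambda_2$, and we set $\vartheta_L=\vartheta(\cdot/L)$. We write $X\lesssim Y$ if $X\leq CY$, and $X\asymp Y$ if $X\lesssim Y\lesssim X$.

\subsection{A magnetic Gabor frame}

Let $B$ be a real antisymmetric $\nu\times\nu$ matrix. On $\caH=L^2(\R^\nu)$, let
\[
\hat v=-\iu\nabla+\tfrac12Bx,\qquad h=\tfrac12|\hat v|^2,\qquad (T_q\varphi)(x)=\ep{-\iu x\cdot Bq/2}\varphi(x-q).
\]
The magnetic translations $T_q$ commute with $\hat v$. For $\nu=2$ and $B\neq0$, $h$ is the Landau Hamiltonian. We use the magnetic Sobolev norms
\[
\|\varphi\|_k^2=\sum_{n\leq k}\sum_{i_1,\dots,i_n}\|\hat v_{i_1}\cdots\hat v_{i_n}\varphi\|^2\asymp\langle\varphi,(1+h)^k\varphi\rangle .
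\]
Multiplication by a bounded function with bounded derivatives is continuous in each of them.

Fix a real normalized $g\in C_c^\infty(\Lambda_1)$, and let $g_q=g(\cdot-q)$. The vectors
\[
\chi_{q,v}=T_q(\ep{\iu v\cdot x}g),\qquad q,v\in\R^\nu,
\]
form a continuous frame. The function $v\mapsto\langle\chi_{q,v},\varphi\rangle$ is the Fourier transform of $T_q^*(g_q\varphi)$, which is supported in $\Lambda_1$, where $\|\cdot\|_k$ is equivalent to the usual Sobolev norm. Hence, uniformly in $q$,
\begin{equation}\label{eq:frame}
\int\jb{v}^{2k}|\langle\chi_{q,v},\varphi\rangle|^2\dd v\asymp\|g_q\varphi\|_k^2,\qquad
|\langle\chi_{q,v},\varphi\rangle|\lesssim\jb{v}^{-k}\|g_q\varphi\|_k .
\end{equation}

\subsection{Anti-Wick quantization}

For a function $s(q,v)$, let $\OpW(s)$ be the Weyl quantization of $(x,p)\mapsto s(x,p+\frac12Bx)$, see~\cite{Folland}. For $\sigma>0$, let
\[
G(q,v)=(2\pi)^{-\nu}\exp\Big(-\frac{|q|^2}{2\sigma^2}-\frac{\sigma^2|v|^2}{2}\Big),\qquad P(z)=\OpW(G(\cdot-z)),\quad z\in\R^{2\nu}.
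\]
In the variables $(q,v)$, the Wigner function of the vector $\ep{-|x|^2/2\sigma^2}$ is a Gaussian. Its covariance is dominated by that of $G$ if $\sigma\leq\sigma_0$, where $\sigma_0\leq1$ depends on $B$; we always assume this. Then $G$ is an average of translates of that Wigner function, and so $P(z)\geq0$. Moreover, $\int P(z)\dd z=1$ and $\Tr P(z)=(2\pi)^{-\nu}$. For a function $\Phi$ of $z=(z_1,\dots,z_N)$, where $z_j=(q_j,v_j)$, we set
\[
\Op(\Phi)=\int\Phi(z)\,P(z_1)\otimes\cdots\otimes P(z_N)\dd z=\OpW(\Phi*G^{\otimes N}).
\]
This map is positive and unital, so that $\|\Op(\Phi)\|\leq\|\Phi\|_\infty$ for every $N$. For an $N$-particle vector $\psi$, the measure $Z\mapsto\langle\psi,\Op(\one_Z)\psi\rangle$ is the \emph{Husimi measure} of $\psi$. On $\caH$, we write $\Pi_u=\Op(\one_{|v|\leq u})$.

\subsection{A velocity cutoff}

Let $\check\vartheta$ be the inverse Fourier transform of $\vartheta$, normalized so that $\int\check\vartheta=1$. For $K\geq1$, let
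\[
\xi(y)=K^\nu\check\vartheta(Ky)\vartheta(2y),\qquad \xi_x=T_x\xi,\qquad S=\int\xi(y)\ep{\iu y\cdot\hat v}\dd y .
\]
The operator $S$ is self-adjoint and bounded uniformly in $K$, and $S\varphi=\int\varphi(x)\xi_x\dd x$. It commutes with $h$, because $\ep{\iu th}$ acts on $\hat v$ by rotations and $\xi$ is radial. The vector $\xi_x$ is supported within distance $1$ of $x$. Since $\|\xi\|_{L^1}\lesssim1$ and $\|h\xi\|_{L^1}\lesssim K^2$,
\begin{equation}\label{eq:xi}
\|\xi_x\|^2\lesssim K^\nu,\qquad\int|\langle\xi_x,\xi_y\rangle|\dd y\lesssim1,\qquad\int|\langle\xi_x,h\xi_y\rangle|\dd y\lesssim K^2 .
\end{equation}

\begin{lemma}\label{lem:one}
Let $k\in\N$ and $u\geq\sigma^{-1}$. With constants independent of $K$, $u$ and $\sigma$,
\[
\|(1-S)\varphi\|\lesssim K^{-k}\|\varphi\|_k,\qquad\|\Pi_u\varphi\|_k\lesssim u^{k+\nu}\|\varphi\|,\qquad\langle\varphi,\Op(|v|^{2k})\varphi\rangle\lesssim\sigma^{-2k}\|\varphi\|_k^2 .
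\]
\end{lemma}

\begin{proof}
We have $\int\xi(y)y^\mu\dd y=\delta_{\mu,0}+O(K^{-k})$ and $\int|\xi(y)||y|^k\dd y\lesssim K^{-k}$. The first bound follows by expanding $\ep{\iu y\cdot\hat v}\varphi$ to order $k$. Next, $\Pi_u=\int\pi_u(y)\ep{\iu y\cdot\hat v}\dd y$, where
\[
\pi_u(y)=(2\pi)^{-\nu}\ep{-|y|^2/2\sigma^2}\int_{|v|\leq u}\ep{-\iu y\cdot v}\dd v,
\]
and $\hat v\,\ep{\iu y\cdot\hat v}=(-\iu\nabla_y-\frac12By)\ep{\iu y\cdot\hat v}$. The second bound follows by integration by parts, since $\|y^\gamma\partial^\mu\pi_u\|_{L^1}\lesssim u^{|\mu|+\nu}$. Finally, $\Op(|v|^{2k})$ is a polynomial of degree $2k$ in $\hat v$ with coefficients $O(\sigma^{-2k})$.
\end{proof}

\section{A Lieb-Robinson bound for pair potentials}\label{sec:LRB}

\subsection{Interacting fermions}

Let $\caA$ be the CAR algebra over $\caH$, represented on the fermionic Fock space $\fF$, and let $\caA_r$ be the subalgebra over $L^2(\Lambda_r)$. Let $\fP$ be the algebra of polynomials in the $a^\sharp(f)$ with $f\in C_c^\infty(\R^\nu)$, where $a^\sharp$ stands for $a$ or $a^*$. For $A\in\fP$, the translate $A_x$ is obtained by replacing each $f$ by $T_xf$. On the $N$-particle space, the Hamiltonian is
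\[
H=H_0+\sum_{j<l}W(x_j-x_l),\qquad H_0=\sum_{j=1}^Nh_j,
\]
and we set $\tau_t(A)=\ep{\iu tH}A\ep{-\iu tH}$. This is a bounded operator on $\fF$, but in general not an element of $\caA$.

We divide $\R^\nu$ into unit cubes $\Delta$. Given points $q_1,\dots,q_N$, let $N_\Delta$ be the number of those in $\Delta$.

\begin{assumption}\label{hyp:W}
$W$ is a real, even Schwartz function, and it is superstable~\cite{Ruelle}: there are $c,c'>0$ such that $\sum_{j,l}W(q_j-q_l)\geq c\sum_\Delta N_\Delta^2-c'N$ for all $N$ and all $q_1,\dots,q_N$.
\end{assumption}

The assumption is in force from now on. An even Schwartz function with $W\geq0$ and $W(0)>0$ is superstable, and no smallness is required. Repeating the point $q_j$ approximately $nc_j$ times and letting $n\to\infty$ gives the weighted form
\begin{equation}\label{eq:superstable}
\sum_{j,l}c_jc_lW(q_j-q_l)\geq c\sum_\Delta\Big(\sum_{q_j\in\Delta}c_j\Big)^2\qquad(c_j\geq0).
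\end{equation}

\subsection{Tempered states}

It is convenient to call a state any positive functional $\omega$ on $\caA$ with $\omega(1)\leq1$. It is \emph{normal} if it is given by a density matrix on $\fF$, in which case it extends to all bounded operators. We write $\|X\|_\omega=\omega(X^*X)^{1/2}$.

\begin{defn}[Tempered state]
A state $\omega$ is tempered if, for every $k\in\N$,
\[
\fm_k(\omega):=\sup_{q,v}\,\jb{v}^k\,\omega\big(a^*(\chi_{q,v})a(\chi_{q,v})\big)<\infty .
\]
\end{defn}

\emph{In what follows, constants depend on $\omega$ only through an upper bound for finitely many $\fm_k(\omega)$.} In particular, they do not depend on the number of particles or on the size of the system.

\begin{ex}
Define the one-particle density matrix $0\leq\varrho\leq1$ of $\omega$ by $\omega(a^*(f)a(f))=\langle f,\varrho f\rangle$. By~\eqref{eq:frame}, $\omega$ is tempered if $\varrho\leq C_k(1+h)^{-k}$ for all $k$. This covers Fermi seas and the thermal states of the free gas. It also covers every state supported in finitely many Landau levels, whatever its correlations, such as the Laughlin states. \hfill$\blacktriangleleft$
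\end{ex}

We shall remove distant particles by the usual localization in Fock space, see e.g.~\cite{Lewin}. Let $J_Lf=\vartheta_Lf\oplus(1-\vartheta_L^2)^{1/2}f$, and let $\Gamma(J_L):\fF\to\fF\otimes\fF$ be the second quantization of this isometry. The unital positive map $A\mapsto\Gamma(J_L)^*(A\otimes1)\Gamma(J_L)$ replaces each $f$ by $\vartheta_Lf$ in Wick ordered monomials. It therefore maps $\caA$ into $\caA$, and it fixes $\caA_L$. We let $\omega_L$ be the composition of $\omega$ with this map.

\begin{lemma}\label{lem:states}
Let $\omega$ be tempered.
\begin{enumerate}
\item[(i)] For $A\in\fP$ with $\|A\|\leq1$, the state $\omega(A_x^*\,\cdot\,A_x)$ is tempered, uniformly in $x$.
\item[(ii)] The state $\omega_L$ is tempered, uniformly in $L\geq1$. It is normal, it coincides with $\omega$ on $\caA_L$, and $\omega_L(\dG((1+h)^k))\lesssim L^\nu$ for every $k$.
\item[(iii)] If $\omega$ is normal, then $\|\omega_L-\omega\|\to0$ as $L\to\infty$.
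\end{enumerate}
\end{lemma}

\begin{proof}
For (i), anticommute $a(\chi_{q,v})$ through $A_x$, and use that $|\langle\chi_{q,v},T_xf\rangle|\lesssim\jb{v}^{-k}\|f\|_k$.

For (ii), write $\varrho=\sum_n|\varphi_n\rangle\langle\varphi_n|$. By~\eqref{eq:frame}, $\omega$ is tempered if and only if $\sup_q\sum_n\|g_q\varphi_n\|_k^2<\infty$ for all $k$. Passing to $\omega_L$ replaces $\varphi_n$ by $\vartheta_L\varphi_n$, which preserves this condition. Moreover, the identity $\vartheta_L\varphi=\int\vartheta_Lg_q^2\varphi\dd q$ gives $\|\vartheta_L\varphi\|_k^2\lesssim\int_{|q|\leq2L+1}\|g_q\varphi\|_k^2\dd q$, and hence the last bound. In particular, $\omega_L$ has finite expected particle number, and such a state is normal~\cite[Theorem 5.2.14]{BR}.

For (iii), note that $\Gamma(J_L)\psi\to\psi\otimes\Omega$ for all $\psi\in\fF$, where $\Omega$ is the vacuum.
\end{proof}

\subsection{The Lieb-Robinson bound}

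Let
\[
p_1=\frac{43}{9},\qquad p_2=\frac{31}{5},\qquad p_3=106 .
\]
We write $[\cdot,\cdot]_\pm$ for the anticommutator if both arguments are odd, and for the commutator otherwise.

\begin{thm}\label{thm:LR}
Let $p>p_\nu$ and $M\in\N$. Let $A,A'\in\fP$ be each even or odd, and let $\omega$ be a tempered normal state. Then
\[
\big\|[\tau_t(A),A'_x]_\pm\big\|_\omega\leq C\jb{x}^{-M}\qquad\text{whenever }|x|\geq|t|^p,
\]
where $C$ does not depend on $x$ and $t$.
\end{thm}

In particular, $\|\{\tau_t(a^\sharp(f)),a^\sharp(T_xf')\}\|_\omega\leq C\jb{t}^{pM}\jb{x}^{-M}$ for all $x$ and $t$. The theorem is a consequence of the following stronger statement, which is proved in Section~\ref{sec:cutoff}.

\begin{thm}\label{thm:approx}
Let $p>p_\nu$. There are even self-adjoint elements $H_r\in\caA_r$, $r\geq1$, such that the automorphisms $\tau^r_t(A)=\ep{\iu tH_r}A\ep{-\iu tH_r}$ have the following properties, for every $M\in\N$ and every tempered normal state $\omega$.
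\begin{enumerate}
\item[(i)] For $A\in\fP$ and $|t|\leq r^{1/p}$, one has $\|\tau_t(A)-\tau_t^r(A)\|_\omega\leq C_A\,r^{-M}$.
\item[(ii)] For $A\in\caA_{r/2}$ and $|t|\leq r^{1/p}$, one has $|\omega(\tau_t(A)-\tau_t^r(A))|\leq C\|A\|\,r^{-M}$.
\end{enumerate}
Moreover:
\begin{enumerate}
\item[(iii)] The state $\omega\circ\tau_t$ is tempered, and each $\fm_k(\omega\circ\tau_t)$ is bounded in terms of $t$ and finitely many $\fm_{k'}(\omega)$.
\end{enumerate}
\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:LR}]
We may assume that $|x|$ is large and that $\|A'\|\leq1$. Apply Theorem~\ref{thm:approx} with an exponent in $(p_\nu,p)$ and with $r=|x|/2$. Since $\tau^r_t(A)\in\caA_r$ has the parity of $A$, we have $[\tau_t^r(A),A'_x]_\pm=0$. With $X=\tau_t(A)-\tau^r_t(A)$, it follows that
\[
\|[\tau_t(A),A_x']_\pm\|_\omega\leq\|XA'_x\|_\omega+\|X\|_\omega .
\]
The first term is the seminorm of $X$ in the state of Lemma~\ref{lem:states}(i). Both terms are thus $O(r^{-M})$.
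\end{proof}

\begin{rem}\label{rem:optimal}
Two features of these results are unavoidable when $B=0$. Firstly, Theorem~\ref{thm:approx}(i) cannot hold in operator norm for $\nu\geq2$. Indeed, by~\cite{Sie2} there is $f\in C_c^\infty$ such that $\tau_t(a^*(f))\notin\caA$ for almost every $t$. Secondly, the light cone cannot be exactly linear. The vacuum expectation of $\{\tau_t(a(f)),a^*(T_xf)\}$ is $\langle f,\ep{-\iu th}T_xf\rangle$, which is of order $t^{-\nu/2}$ along almost every ray $x=vt$, by stationary phase. We do not expect the values $p_\nu$ to be optimal, and we do not know whether every $p>1$ is allowed. \hfill$\blacktriangleleft$
\end{rem}

\subsection{Existence of the dynamics}

We now consider states with possibly infinitely many particles.

\begin{cor}\label{cor:dynamics}
Let $\omega$ be a tempered state, with GNS representation $\pi_\omega$, and let $t\in\R$.
\begin{enumerate}
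\item[(i)] For every $A\in\caA$, $\pi_\omega(\tau_t^r(A))$ converges strongly as $r\to\infty$, locally uniformly in $t$.
\item[(ii)] The limit $\omega^t=\lim_{L\to\infty}\omega_L\circ\tau_t$ exists pointwise on $\caA$, and it equals $\lim_{r\to\infty}\omega\circ\tau^r_t$. The state $\omega^t$ is tempered, and $(\omega^t)^s=\omega^{t+s}$.
\end{enumerate}
\end{cor}

\begin{proof}
Let $A\in\fP$, and let $r\leq r'$ be large. Then $X=\tau_t^r(A)-\tau_t^{r'}(A)$ belongs to $\caA_{r'}$. By Lemma~\ref{lem:states}(ii) and Theorem~\ref{thm:approx}(i), $\|X\|_\omega=\|X\|_{\omega_{r'}}\lesssim r^{-1}$. The same holds for the states $\omega(A'^*\,\cdot\,A')$ with $A'\in\fP$ and $\|A'\|\leq1$. Since $\fP$ is dense in $\caA$ and the $\tau_t^r$ are isometric, (i) follows.

For $A\in\fP$ and $L\geq r$ large, Theorem~\ref{thm:approx} gives $\omega_L(\tau_t(A))=\omega(\tau_t^r(A))+O(r^{-1})$. Hence the two limits in (ii) exist and agree. The states $\omega_L\circ\tau_t$ are normal and tempered uniformly in $L$, so that $\omega^t$ is tempered. For the same reason, $\omega_L(\tau_t(\tau_s^r(A)))=\omega_L(\tau_{t+s}(A))+O(r^{-1})$ uniformly in $L$. Letting $L\to\infty$ and then $r\to\infty$ yields $(\omega^t)^s=\omega^{t+s}$.
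\end{proof}

\section{Removing the ultraviolet cutoff}\label{sec:cutoff}

\subsection{The frame dynamics}

Let $K\geq1$, $\ell\geq2$ and $\nu_*=\max\{\nu,2\}$. We set $W^\ell=W\one_{|x|\leq\ell}$ and $a_x=a(\xi_x)$. For a bounded measurable set $\Lambda$, let
\[
H^K_\Lambda=\int_{\Lambda\times\Lambda}\Big(\langle\xi_x,h\xi_y\rangle\,a_x^*a_y+\tfrac12W^\ell(x-y)\,a_x^*a_y^*a_ya_x\Big)\dd x\dd y\;\in\caA .
\]
This is a continuous analogue of the frame interactions of~\cite{BDN}. As $\Lambda\nearrow\R^\nu$, it converges strongly on each $N$-particle space to the bounded operator
\[
H^K=\sum_jS_j^2h_jS_j^2+\sum_{j<l}S_jS_lW^\ell(x_j-x_l)S_jS_l .
\]
We denote the corresponding dynamics by $\tau^{K,\Lambda}_t$ and $\tau^K_t$. The next lemma is obtained by the iteration familiar from~\cite{GNRS,BDN}, keeping track of $K$.

\begin{lemma}\label{lem:frameLR}
Let $r\geq100\ell$ and $n=\lfloor r/10\ell\rfloor$. For all $A\in\caA_{r/2}$,
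\[
\|\tau_t^K(A)-\tau_t^{K,\Lambda_{r-1}}(A)\|\leq C\|A\|\,|t|\,(rK)^6\Big(\frac{CK^{\nu_*}|t|}{n}\Big)^n .
\]
\end{lemma}

\begin{proof}
The anticommutation relations give
\[
[H^K_\Lambda,a_x]=-\int_{\Lambda\times\Lambda}\langle\xi_x,\xi_y\rangle\Big(\langle\xi_y,h\xi_{y'}\rangle a_{y'}+W^\ell(y-y')a_{y'}^*a_{y'}a_y\Big)\dd y\dd y' .
\]
Only points within distance $2\ell$ of $x$ contribute. Let $d_t(x)=\|\tau_t^{K,\Lambda}(a_x)-\tau_t^{K,\Lambda'}(a_x)\|$. If $\Lambda$ and $\Lambda'$ coincide within distance $2\ell$ of $x$, then~\eqref{eq:xi} yields, for $t\geq0$,
\[
d_t(x)\leq CK^{\nu_*}\int_0^t\sup_{|x'-x|\leq2\ell}d_s(x')\dd s,
\]
and similarly for $t<0$. If they coincide within distance $2n\ell$, iteration gives
\begin{equation}\label{eq:iteration}
d_t(x)\leq2\|a_x\|\,(CK^{\nu_*}|t|)^n/n!\,.
\end{equation}

Now let $\Lambda=\Lambda_{r-1}$, and let $\Lambda'\supset\Lambda$ be bounded. By Duhamel's formula, it suffices to bound $[H^K_{\Lambda'}-H^K_\Lambda,\tau^{K,\Lambda}_s(A)]$ for $|s|\leq|t|$. We have $\tau_s^{K,\Lambda}(A)\in\caA_r$. Hence only monomials $X$ whose two points $x,y$ satisfy $r-1-\ell\leq|x|,|y|\leq r+1+\ell$ contribute. For these, $\|[X,\tau_s^{K,\Lambda}(A)]\|=\|[\tau_{-s}^{K,\Lambda}(X),A]\|$. Replace $\Lambda$ in the last expression by its intersection with the ball of radius $r/4$ around $x$. The evolved monomial is then even and supported away from $\Lambda_{r/2}$, so it commutes with $A$. The error of this replacement is controlled by~\eqref{eq:iteration}, applied to each factor of $X$. We integrate over $x,y$ using~\eqref{eq:xi}, and let $\Lambda'\nearrow\R^\nu$.
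\end{proof}

\subsection{Absence of fast particles}

We set
\[
\alpha=\frac\nu4+\frac29,\qquad\beta=\min\Big\{\frac\nu4,1-\alpha\Big\}>0,\qquad\text{so that}\quad p_\nu=\frac{\nu_*\alpha+\beta}{\beta}.
\]
Let $\delta>0$ be small and fixed, and let $R$ be a large parameter. We put
\[
E=R^\nu,\qquad V=R^\alpha,\qquad\sigma=R^{-\delta},\qquad K=R^{\alpha+190\delta},\qquad\ell=R^\delta .
\]
Let $\kappa(q)=\jb{q}^{-10}$ and $\rho(q)=\jb{q/R}^{-4}$, and write $\kappa_{jl}=\kappa(q_l-q_j)$ and $\rho_{jl}=\rho(q_l-q_j)$. For a configuration $z$, the density and the energy around the particle $j$ are measured by
\[
n_j=\sum_l\kappa_{jl}\geq1,\qquad\caE_j=\sum_l\rho_{jl}\,(|v_l|^2+n_l).
\]
We define the set of good configurations, and the operator that detects its complement, by
\[
\caG_\lambda=\{z:\ |v_j|\leq\lambda V\text{ and }\caE_j\leq\lambda E\text{ for all }j\},\qquad Q_\lambda=\Op(1-\one_{\caG_\lambda}).
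\]

\begin{prop}\label{prop:key}
There is a numerical constant $c_0$ such that the following holds if $\delta$ is small enough. For all $D,M\in\N$ there is $C$ such that, on the $N$-particle space,
\[
\ep{\iu tH}Q_{\lambda^3}\ep{-\iu tH}\leq C\,(Q_\lambda+R^{-M})
\]
whenever $N\leq R^D$, $R^{20\delta}\leq\lambda\leq R^{70\delta}$ and $|t|\leq R^{\beta-c_0\delta}$.
\end{prop}

We defer the proof to Section~\ref{sec:proofs}. The restriction on $N$ is harmless because $D$ is arbitrary: it will suffice to apply the proposition to the localized states $\omega_L$.

To treat mixed states, we regard the square root of a density matrix as a vector in the space of Hilbert-Schmidt operators, on which observables act from the left. We write $O(R^{-\infty})$ for a quantity that is $O(R^{-M})$ for every $M$. An $R$-dependent vector $\psi$ of bounded norm is \emph{$\lambda$-regular} if, for some $D$, it contains at most $R^D$ particles and
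\[
\|(1+H_0)^2\psi\|\lesssim R^D,\qquad\langle\psi,Q_\lambda\psi\rangle=O(R^{-\infty}).
\]
A $\lambda$-regular vector is $\lambda'$-regular for all $\lambda'\geq\lambda$.

\begin{lemma}\label{lem:regular}
Let $|t|\leq R^{\beta-c_0\delta}$.
\begin{enumerate}
\item[(i)] Let $\omega$ be tempered, let $L$ be at most a fixed power of $R$, and let $M\in\N$. The square root of the density matrix of $\omega_L$ is $\psi+O(R^{-M})$, where $\psi$ is $R^{20\delta}$-regular.
\item[(ii)] If $\psi$ is $\lambda$-regular, with $R^{20\delta}\leq\lambda\leq R^{70\delta}$, then $\ep{-\iu tH}\psi$ is $\lambda^3$-regular.
\item[(iii)] If $\psi$ is $R^{60\delta}$-regular and $A\in\fP$, then $A\psi$ is $R^{61\delta}$-regular.
\item[(iv)] If $\psi$ is $R^{61\delta}$-regular, then $\|(\ep{-\iu tH}-\ep{-\iu tH^K})\psi\|=O(R^{-\infty})$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $\psi$ be obtained by projecting onto $N\leq R^D$. By Lemma~\ref{lem:states}(ii) and Markov's inequality, the error is $O(R^{-M})$ if $D$ is large. The same lemma and $H_0^4\leq N^3\dG(h^4)$ give the bound on $H_0^2\psi$.

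Let $s=R^{2\delta}$. By Lemma~\ref{lem:one}, the Husimi probability that some $|v_j|$ exceeds $s$ is at most $C_k(\sigma s)^{-2k}L^\nu$ for every $k$, which is $O(R^{-\infty})$. Next, let $N'_\Delta$ count the particles with $q_j\in\Delta$ and $|v_j|\leq s$, and let $P_\Delta$ be the quantization of the indicator function of this subset of $\R^{2\nu}$. Then $\Tr P_\Delta\lesssim s^\nu$. If $P_\Delta$ has eigenvalues $\pi_i$ and eigenvectors $\varphi_i$, the $k$-th factorial moment of $N'_\Delta$ is the expectation of
\[
\sum_{i_1,\dots,i_k}\pi_{i_1}\cdots\pi_{i_k}\,a^*(\varphi_{i_1})\cdots a^*(\varphi_{i_k})a(\varphi_{i_k})\cdots a(\varphi_{i_1})\leq(\Tr P_\Delta)^{k-1}\dG(P_\Delta).
\]
Summing over $\Delta$, the probability that some $N_\Delta'$ exceeds $s^{\nu+1}$ is at most $C_kR^Ds^{-k}$, which is $O(R^{-\infty})$. Outside of these two events, $N_\Delta\leq s^4$ for all $\Delta$, and so $\caE_j\lesssim s^8E$ for all $j$. Hence $z\in\caG_{R^{20\delta}}$.

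(ii) The interaction is bounded by $CN^2$. It is also bounded on the domain of $H_0$, by a power of $N$. Therefore, the graph norms of $H_0^2$ and $H^2$ are equivalent up to a power of $N$. The latter is conserved, and the claim follows from Proposition~\ref{prop:key}.

(iii) The bound on $H_0^2A\psi$ follows from $[H_0,a^\sharp(f)]=\pm a^\sharp(hf)$. Removing a particle maps $\caG_\lambda$ into $\caG_\lambda$. On the $N$-particle space, this gives $a^*(f)Q_\lambda a(f)\leq N\|f\|^2Q_\lambda$.

Adding a particle with $|v|\leq V$ maps $\caG_\lambda$ into $\caG_{C\lambda}$. Indeed, each $n_l$ at most doubles and $V^2\leq E$. Moreover, a decomposition into cubes of side $R$ shows that $\sum_l\rho(q_l-q)(|v_l|^2+n_l)\lesssim\max_j\caE_j$ for every $q\in\R^\nu$. Now $a^*(f)\psi$ is $\sqrt{N+1}$ times the antisymmetric projection of $f\otimes\psi$, and $Q_{C\lambda}\geq0$ commutes with this projection. Hence
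\[
a(f)Q_{C\lambda}a^*(f)\leq(N+1)\big(\|f\|^2Q_\lambda+\langle f,(1-\Pi_V)f\rangle\big).
\]
The last term is $O(R^{-\infty})$ by Lemma~\ref{lem:one}. We apply these bounds to each factor of each monomial of $A$.

(iv) By Duhamel's formula and (ii), it suffices to show that $\|(H-H^K)\varphi\|=O(R^{-\infty})$ if $\varphi$ is $\lambda$-regular with $\lambda=R^{183\delta}$. Let $u=\lambda V=KR^{-7\delta}$. Then $\|(1-\Pi_u)_j\varphi\|^2\leq\langle\varphi,Q_\lambda\varphi\rangle$. Let $X$ be either $1$ or $W(x_j-x_l)$. Lemma~\ref{lem:one} gives $\|(1-S_j)X(\Pi_u)_j\|\lesssim K^{-k}u^{k+\nu}$ for every $k$. Therefore
\[
\|(1-S_j)X\varphi\|=O(R^{-\infty}).
\]
Together with $\|W-W^\ell\|_\infty=O(R^{-\infty})$, this bounds each of the at most $R^{2D}$ interaction terms of $(H-H^K)\varphi$. For the kinetic terms, we use that $S$ commutes with $h$, so that $\|h_j(1-S_j^4)\varphi\|^2\lesssim\|h_j^2\varphi\|\,\|(1-S_j)\varphi\|=O(R^{-\infty})$.
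\end{proof}

\subsection{The proof of Theorem~\ref{thm:approx}}

Let $c_1=\max\{c_0,600\}$, and choose $\delta$ so small that $\beta-c_1\delta\geq(\nu_*\alpha+\beta)/p$. For large $r$, define $R$ by $r=R^{\nu_*\alpha+\beta}$, and set
\[
H_r=H^K_{\Lambda_{r-1}}\in\caA_r .
\]
For small $r$, we set $H_r=0$, and there is nothing to prove. If $|t|\leq r^{1/p}$, then $|t|\leq R^{\beta-c_1\delta}$ and $K^{\nu_*}|t|\leq rR^{-30\delta}$. Lemma~\ref{lem:frameLR} thus gives
\begin{equation}\label{eq:normapprox}
\|\tau_t^K(A)-\tau_t^r(A)\|=\|A\|\,O(R^{-\infty})\qquad(A\in\caA_{r/2}).
\end{equation}

We first prove (i) and (ii) with $\omega$ replaced by $\omega_L$, where $L\leq2r$. Let $\psi$ be as in Lemma~\ref{lem:regular}(i). For $A\in\fP$,
\[
(\tau_t(A)-\tau_t^K(A))\psi=(\ep{\iu tH}-\ep{\iu tH^K})A\ep{-\iu tH}\psi+\ep{\iu tH^K}A(\ep{-\iu tH}-\ep{-\iu tH^K})\psi .
\]
Both $\psi$ and $A\ep{-\iu tH}\psi$ are $R^{61\delta}$-regular, so both terms are $O(R^{-\infty})$. For an arbitrary bounded $A$,
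\[
|\langle\psi,(\tau_t(A)-\tau^K_t(A))\psi\rangle|\leq2\|A\|\,\|(\ep{-\iu tH}-\ep{-\iu tH^K})\psi\|=\|A\|\,O(R^{-\infty}).
\]
Together with~\eqref{eq:normapprox}, this proves (i) and (ii) for $\omega_L$.

Next, let $A\in\fP$ and $r\leq r'\leq2r$. The element $X=\tau_t^r(A)-\tau_t^{r'}(A)$ belongs to $\caA_{2r}$. We may thus evaluate it in $\omega_{2r}$, where both of its terms are close to $\tau_t(A)$. This gives $\|X\|_\omega\lesssim r^{-M}$. By a dyadic summation, the same bound holds for all $r'\geq r$. Finally,
\[
\|\tau_t(A)-\tau_t^{r'}(A)\|_\omega^2\leq\|\tau_t(A)-\tau_t^{r'}(A)\|_{\omega_{r'}}^2+4\|A\|^2\|\omega-\omega_{r'}\|,
\]
which tends to zero as $r'\to\infty$ by Lemma~\ref{lem:states}(iii). This proves (i). The same summation and limit, applied to expectation values, prove (ii).

It remains to prove (iii). Magnetic translations commute with $H$ and preserve the $\fm_k$. It therefore suffices to consider $A=a^*(\chi)a(\chi)$, where $\chi=\chi_{0,v}$ and $|v|$ is large in terms of $t$. Let $L=|v|^k$. We apply (ii) with $r=L$ to both $\omega$ and $\omega_L$, which agree on $\tau^L_t(A)$, and obtain
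\[
\omega(\tau_t(A))=\omega_L(\tau_t(A))+O(|v|^{-k}).
\]
We now use Lemma~\ref{lem:regular} with $R=|v|^{1/2}$. It gives $\omega_L(\tau_t(A))=\|a(\chi)\varphi\|^2+O(|v|^{-k})$, where $\varphi$ is $\lambda$-regular with $\lambda=R^{60\delta}$. Let $u=\lambda V\leq R$. Then
\[
\|a(\chi)\varphi\|\leq\|\Pi_u\chi\|+\langle\varphi,\dG(1-\Pi_u)\varphi\rangle^{1/2}.
\]
The second term is $O(R^{-\infty})$ because $\dG(1-\Pi_u)\leq NQ_\lambda$. By~\eqref{eq:frame} and Lemma~\ref{lem:one}, the first one is at most $C_n|v|^{-n}u^{n+\nu}$ for every $n$. Hence $\omega(\tau_t(A))\lesssim|v|^{-k}$. \qed

\section{Additional proofs}\label{sec:proofs}

This section is devoted to Proposition~\ref{prop:key}. The statistics of the particles plays no role in it.

\subsection{The evolution of the Husimi measure}

Up to a small error, the Husimi measure evolves according to a Liouville equation with higher order corrections. The essential point is the form of these corrections: each contains a velocity derivative, and none consists of exactly two velocity derivatives. This is why they do not spoil the conservation of energy.

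\begin{lemma}\label{lem:generator}
Let $k\geq3$. There are real Schwartz functions $w$ and $w_{\mu\gamma}$, depending on $k$ and $\sigma$ but not on $N$, with the following properties. The function $w$ is even, and $\sigma^{-2}(w-W)$ and the $w_{\mu\gamma}$ are bounded in Schwartz space uniformly in $\sigma$. Let $F_l=-\sum_{l'}\nabla w(q_l-q_{l'})$ and
\begin{equation}\label{eq:L}
\caL=\sum_l\Big(v_l\cdot\partial_{q_l}+(F_l+Bv_l)\cdot\partial_{v_l}-\sigma^{-2}\partial_{q_l}\cdot\partial_{v_l}\Big)+\sum_{l<l'}\sum_{\mu,\gamma}w_{\mu\gamma}(q_l-q_{l'})\,\partial_v^\mu\partial_q^\gamma .
\end{equation}
In the last sum, the derivatives act on the particles $l$ and $l'$, one has $|\mu|,|\gamma|\leq k$, and either $|\mu|\geq3$ or $|\mu|,|\gamma|\geq1$. If $\Phi$ and all its derivatives decrease rapidly in the velocities, uniformly in the positions, then
\begin{equation}\label{eq:remainder}
\big\|\iu[H,\Op(\Phi)]-\Op(\caL\Phi)\big\|\leq C_kN^2\Big(\sigma^k\max_{|\gamma|\leq2k}\|\partial_z^\gamma\Phi\|_\infty+\max_{|\mu|=k}\|\partial_v^\mu\Phi\|_\infty\Big).
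\end{equation}
\end{lemma}

\begin{proof}
We write $G$ for $G^{\otimes N}$, and $s=\Phi*G$. Since $H_0$ is quadratic, $\iu[H_0,\OpW(s)]$ has the Weyl symbol $\sum_l(v_l\cdot\partial_{q_l}+Bv_l\cdot\partial_{v_l})s$. We have $v_lG=-\sigma^{-2}\partial_{v_l}G$, and $B$ is antisymmetric. This symbol is therefore the convolution with $G$ of
\[
\sum_l\big(v_l\cdot\partial_{q_l}+Bv_l\cdot\partial_{v_l}-\sigma^{-2}\partial_{q_l}\cdot\partial_{v_l}\big)\Phi .
\]

Now fix a pair $l<l'$, and write $Y(x)=W(x_l-x_{l'})$ as a superposition of plane waves $\ep{\iu\xi\cdot x}$, with a rapidly decreasing amplitude. All remainders will be estimated by
\begin{equation}\label{eq:planewave}
\big\|\OpW\big(\ep{\iu\xi\cdot x}(\Phi'*G)\big)\big\|=\big\|\ep{\iu\xi\cdot x/2}\,\Op(\Phi')\,\ep{\iu\xi\cdot x/2}\big\|\leq\|\Phi'\|_\infty .
\end{equation}
The Weyl symbol of $\iu[\ep{\iu\xi\cdot x},\OpW(s)]$ is $\iu\ep{\iu\xi\cdot x}\big(s(x,v-\frac\xi2)-s(x,v+\frac\xi2)\big)$. We expand it in $\xi$ to order $k$. The symbol of $\iu[Y,\OpW(s)]$ is then
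\[
-\sum_{|\mu|<k,\ |\mu|\text{ odd}}c_\mu\,\partial^\mu Y(x)\,\big((\partial_v^\mu\Phi)*G\big)(x,v),
\]
with real $c_\mu$, and $c_\mu=1$ for $|\mu|=1$. By~\eqref{eq:planewave}, the remainder has operator norm at most $C_k\max_{|\mu|=k}\|\partial_v^\mu\Phi\|_\infty$.

It remains to move $\partial^\mu Y(x)$ inside the convolution, whose position variable we call $q$. We expand $\partial^\mu Y(x)$ around $q$ to order $k$, and we use the Hermite identity
\[
(x-q)^\gamma G=\sum_{\gamma'\leq\gamma,\ \gamma-\gamma'\text{ even}}c_{\gamma\gamma'}\,\sigma^{|\gamma|+|\gamma'|}\,\partial^{\gamma'}G,
\]
where $G$ and its position derivatives are evaluated at $x-q$. After integration by parts, the Taylor polynomial produces terms of the form $\big(w_{\mu\gamma}\,\partial_v^\mu\partial_q^\gamma\Phi\big)*G$. The coefficient of the term without position derivatives on $\Phi$ is $-c_\mu\partial^\mu(\mathcal{P}Y)$. Here $\mathcal{P}=1+O(\sigma^2)$ is a real differential operator with constant coefficients, containing only even orders. We define $w$ by $(\mathcal{P}Y)(q)=w(q_l-q_{l'})$. The terms with $|\mu|=1$ and $\gamma=0$ then add up to $\sum_lF_l\cdot\partial_{v_l}$.

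For a plane wave, the Taylor remainder is an integral over $\theta\in[0,1]$ of bounded multiples of $(\xi\cdot(x-q))^k\ep{\iu\theta\xi\cdot x}\ep{\iu(1-\theta)\xi\cdot q}$. The Hermite identity, integration by parts and~\eqref{eq:planewave} bound its contribution by $C_k\sigma^k\jb{\xi}^{2k}\max_{|\gamma|\leq2k}\|\partial_z^\gamma\Phi\|_\infty$. Summing over the pairs gives~\eqref{eq:remainder}.
\end{proof}

\subsection{Local superstability}

We write $w_{jl}=w(q_j-q_l)$, $\nabla w_{jl}=(\nabla w)(q_j-q_l)$ and $U_j=\sum_lw_{jl}$. Then $|U_j|+|F_j|\lesssim n_j$. Peetre's inequality gives the first bound in
\begin{equation}\label{eq:n}
n_l\lesssim n_j/\kappa_{jl},\qquad n_j^2\lesssim\sum_l\kappa_{jl}n_l .
\end{equation}
The second one follows from the Cauchy-Schwarz inequality over unit cubes, since $n_l\gtrsim N_\Delta$ for $q_l\in\Delta$. We call a weight $\phi>0$ \emph{moderate} if $\phi(q')\lesssim\phi(q)\jb{q-q'}^6$.

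\begin{lemma}\label{lem:super}
Let $\phi$ be moderate, with $|\nabla\phi|\lesssim\phi/\lambda$. If $\lambda$ is large and $\sigma$ is small, then $\sum_l\phi(q_l)U_l\asymp\sum_l\phi(q_l)n_l$ for every configuration.
\end{lemma}

\begin{proof}
Only the lower bound needs a proof. Let $c_l=\phi(q_l)^{1/2}$. Since $w$ is even,
\[
\sum_l\phi(q_l)U_l=\sum_{l,l'}c_lc_{l'}w_{ll'}+\frac12\sum_{l,l'}(c_l-c_{l'})^2w_{ll'} .
\]
We have $|c_l-c_{l'}|\lesssim\lambda^{-1}c_l\jb{q_l-q_{l'}}^4$. Dropping the second sum and replacing $w$ by $W$ in the first one therefore costs $O(\lambda^{-2}+\sigma^2)\sum_l\phi(q_l)n_l$. By~\eqref{eq:superstable}, what remains is at least $c\sum_\Delta(\sup_\Delta\phi)N_\Delta^2$. This dominates a multiple of $\sum_l\phi(q_l)n_l$, by the Cauchy-Schwarz inequality and the integrability of $\kappa(q)\jb{q}^6$.
\end{proof}

\subsection{The proof of Proposition~\ref{prop:key}}

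Let us first explain the idea. As long as all velocities are of order $V$ at most, the energy in a ball of radius $R$ remains of order $E$ for a time $R/V$. The energy of the particle $j$ changes at the rate $-\sum_l\nabla w_{jl}\cdot v_l$, which can then be as large as $E^{3/4}$. In three dimensions this exceeds $V^2$, and two further facts are needed. A very fast particle cannot stay close to a concentration of slow ones. Among fast particles, only relative velocities matter, by conservation of momentum, and two particles with a large relative velocity separate quickly. The correctors $\fc'_j$ and $\fc''_j$ below turn these facts into pointwise inequalities.

Complex conjugation reverses $t$, $B$ and the velocities, so we may assume that $t\geq0$. We may also assume that $R$ is large. The order $k$ in Lemma~\ref{lem:generator} and an integer $m$ will be chosen at the end. Constants $C,c>0$ and those implicit in $\lesssim$ may depend on $k,m,D,\delta$, but not on $R,N,\lambda,z$. We write $X\preccurlyeq Y$ if $|X|\lesssim R^{c_*\delta}Y$ for a \emph{numerical} constant $c_*$, which may change from line to line and does not depend on $k$ and $m$. Thus $\lambda$, $\sigma^{-1}$ and every power of $\log R$ are $\preccurlyeq1$. We set $\varepsilon=V/R\leq R^{-\beta}$ and $Z_0=E^{3/2}/V^2$. The value of $\alpha$ gives
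\begin{equation}\label{eq:exponents}
R^{2/9}E^{1/4}=V\leq E^{1/2},\qquad
\varepsilon=\frac{Z_0^{3/4}}{V^2}=\frac{R^{-5/9}E^{1/2}}{V}=\frac{R^{-5/9}VZ_0}{E}=\frac{R^{1/9}E^{5/4}}{V^4}.
\end{equation}

\medskip\noindent\emph{Step 1: The Lyapunov function.}
The particle $l$ is called \emph{fast} if $|v_l|\geq V$. Let
\[
\eta(v)=\tfrac12|v|^2\vartheta(v/V),\qquad\zeta_l=1-\vartheta(v_l/V).
\]
Let $\theta$ be a smooth, odd, non-decreasing function, with $\theta=0$ on $[0,1]$ and $\theta=1$ on $[2,\infty)$. For $1\leq i\leq\nu$, let $b_i(q)=\lambda\arctan(q^i/\lambda)$ and $b_i'(q)=\jb{q^i/\lambda}^{-2}$, where $q^i$ is the $i$-th component of $q$. For functions $\phi$ and $e$ on $\R^\nu$, let
\[
X_j[\phi,e]=\sum_l\phi(q_l-q_j)\big(e(v_l)+\tfrac12U_l\big).
\]
The \emph{basic functions} are
\[
x_j=\frac{X_j[\rho,\frac12|v|^2]}{\lambda E},\qquad y_j=\frac{\frac12|v_j|^2+U_j}{(\lambda V)^2},\qquad\fc_j=\fc_j'+\fc_j'',
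\]
where
\begin{align*}
\fc_j'&=\frac{R^{-5/9}}{E}\sum_i\theta\Big(\frac{v_j^i}{\lambda V}\Big)X_j[\rho b_i,\eta],\\
\fc_j''&=\frac{R^{1/9}}{V^2}\sum_i\sum_l\zeta_l\,\theta\Big(\frac{v_j^i-v_l^i}{E^{1/4}}\Big)\,(\rho b_i)(q_l-q_j).
\end{align*}
By Lemma~\ref{lem:super}, $x_j\asymp\caE_j/(\lambda E)$ on the whole phase space. We define
\[
\Theta_j'=\lambda^{-m}(1+x_j)^m,\qquad\Theta_j=\lambda^{-m}(1+y_j^2)^m\ep{\fc_j},\qquad\Psi=\sum_j(\Theta'_j+\Theta_j),\qquad\Phi=\ep{-\Psi}.
\]

Let $\mathcal{O}=\{\Psi\leq\log^2R\}$. On $\mathcal{O}$, we have $\caE_j\lesssim\lambda^2E\log^2R$ for all $j$. Whenever $\caE_j\leq\lambda^3E$, the definitions and~\eqref{eq:n} give
\begin{equation}\label{eq:apriori}
\caE_j\preccurlyeq E,\qquad n_j\preccurlyeq E^{1/2},\qquad\sum_{l\text{ fast}}\rho_{jl}\preccurlyeq\frac{E}{V^2},\qquad\fc_j''\preccurlyeq R^{-7/9},\qquad\fc_j\preccurlyeq R^{-5/9}.
\end{equation}
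In particular $|\fc_j|\leq1$, and $|U_j|\leq V^2$. On $\mathcal{O}$, it follows that $y_j^2\lesssim\lambda\log^2R$, and hence that $|v_j|\leq\lambda^3V$. Thus $\mathcal{O}\subset\caG_{\lambda^3}$. On $\caG_\lambda$, all basic functions are bounded, so that $\Psi\lesssim N\lambda^{-m}$. We conclude that
\begin{equation}\label{eq:sandwich}
\tfrac12(1-\one_{\caG_{\lambda^3}})\leq1-\Phi\leq(1-\one_{\caG_\lambda})+CN\lambda^{-m}.
\end{equation}

Everywhere, $|v_j|^2\lesssim\lambda^2E(1+\Psi)$. Any given derivative of a basic function is bounded by a polynomial in $R$, $N$ and the velocities, hence by a polynomial in $R$ and $\Psi$. Therefore $\Phi$ satisfies the hypothesis of Lemma~\ref{lem:generator}. Moreover, $\caL\Phi$ and all derivatives of $\Phi$ are $O(R^{-\infty})$ outside of $\mathcal{O}$. In Steps 2 to 5 we work on $\mathcal{O}$, where~\eqref{eq:apriori} holds and $|v_j|\preccurlyeq V$.

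\medskip\noindent\emph{Step 2: The chain rule.}
For a function $y$, let $|y|_{v_l}$ be the largest modulus of a derivative of $y$ of order at most $2k$ that contains at least one derivative in $v_l$. Define $|y|_{q_l}$ similarly, and let
\[
\Xi(y)=\sum_l\big(n_l^{3/2}|y|_{v_l}^2+n_l^{1/2}|y|_{q_l}^2\big).
\]
All derivatives of $\rho$ of positive order are $O(\rho/R)$, and those of $b_i$ are $O(b_i')$. Differentiating the definitions, and using~\eqref{eq:exponents} and~\eqref{eq:apriori}, we find
\begin{align*}
|x_j|_{v_l}&\preccurlyeq\frac{\rho_{jl}\jb{v_l}}{E},&
|x_j|_{q_l}&\preccurlyeq\frac{\delta_{jl}}{R}+\frac{\rho_{jl}(n_l+|v_l|^2/R)}{E},\\
|y_j|_{v_l}&\preccurlyeq\frac{\delta_{jl}}{V},&
|y_j|_{q_l}&\preccurlyeq\frac{\delta_{jl}n_j+\kappa_{jl}}{V^2},\\
|\fc_j|_{v_l}&\preccurlyeq R^{-5/9}\Big(\frac{\delta_{jl}}{E^{1/4}}+\frac{\rho_{jl}\jb{v_l}}{E}\Big),&
|\fc_j|_{q_l}&\preccurlyeq R^{-5/9}\Big(\delta_{jl}+\frac{\rho_{jl}(n_l+|v_l|^2)}{E}\Big).
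\end{align*}
All these quantities are at most $1$ if $\delta$ is small. We square them and sum over $l$, using $\caE_j\preccurlyeq E$, $n_l+|v_l|^2/R\preccurlyeq E^{1/2}$ and~\eqref{eq:n}. This gives
\begin{equation}\label{eq:Xi}
\Xi(x_j)\preccurlyeq E^{-1/4}\leq R^{-\beta},\qquad\Xi(y_j)\preccurlyeq\frac{n_j^{3/2}}{V^2},\qquad\Xi(\fc_j)\preccurlyeq R^{-10/9}E^{1/4}\leq\varepsilon .
\end{equation}
Pure velocity derivatives of a basic function $y$ satisfy $\partial_v^\mu y\preccurlyeq E^{-|\mu|/4}$ for $\mu\neq0$, and hence $|\partial_v^\mu y|\lesssim R^{-|\mu|/5}$.

For a basic function $y$, let $\Theta(y)$ be the term of $\Psi$ that depends on it. All derivatives of $\Theta(y)$ with respect to the basic functions are $O(\Theta(y))$. Since $(1+\Psi)^{2k}\ep{-\Psi}$ is bounded, the chain rule and the last paragraph of Step 1 give, on the whole phase space,
\begin{equation}\label{eq:derivatives}
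\|\partial_z^\gamma\Phi\|_\infty\lesssim1\quad(|\gamma|\leq2k),\qquad\|\partial_v^\mu\Phi\|_\infty\lesssim R^{-k/5}\quad(|\mu|=k).
\end{equation}

Now let $\partial$ be a derivative of order at least two that occurs in $\caL$. It acts on two particles $l,l'$, or on a single one, and it contains a velocity derivative. By Fa\`a di Bruno's formula, $\ep{\Psi}\partial\Phi+\sum_y\frac{\partial\Psi}{\partial y}\,\partial y$ is a sum of products of at least two derivatives of basic functions. In each product, we keep a factor that contains a velocity derivative and one further factor, and we bound the others by $1$. The result is at most a constant times
\[
(1+\Psi)^{2k}\sum_{y,y'}\varpi(y,y')\big(|y|_{v_l}+|y|_{v_{l'}}\big)\big(|y'|_{v_l}+|y'|_{v_{l'}}+|y'|_{q_l}+|y'|_{q_{l'}}\big).
\]
Here $\varpi(y,y')$ is $\Theta(y)\Theta(y')$, increased by $\Theta(y)$ if $y$ and $y'$ belong to the same term of $\Psi$. The coefficient of $\partial$ in $\caL$ is $O(\sigma^{-2}\kappa_{ll'}^3)$. We use $2ss'\leq n_l^{1/2}s^2+n_l^{-1/2}s'^2$ and~\eqref{eq:n}. The sum over $l,l'$ of $\kappa_{ll'}^3$ times the two brackets is then $O(\Xi(y)+\Xi(y'))$. Therefore
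\begin{equation}\label{eq:chain}
\ep{\Psi}\caL\Phi+\sum_y\frac{\partial\Psi}{\partial y}\,\caL y\;\preccurlyeq\;\sum_y\Theta(y)\,\Xi(y).
\end{equation}

\medskip\noindent\emph{Step 3: Local conservation of energy.}
Suppose that all derivatives of $\phi$ of positive order are $O(\bar\phi)$, where $\bar\phi$ is moderate. Let $e$ be either $\frac12|v|^2$ or $\eta$. We write $\phi_l=\phi(q_l-q_j)$ and $e_l=e(v_l)$. Since $e$ is radial, the magnetic force drops out, and the first order part of $\caL X_j[\phi,e]$ is
\[
\sum_l\nabla\phi_l\cdot(v_l-v_j)\big(e_l+\tfrac12U_l\big)-\frac14\sum_{l,l'}(\phi_l-\phi_{l'})\nabla w_{ll'}\cdot(v_l+v_{l'})+\sum_l\phi_l\,(\nabla e_l-v_l)\cdot F_l .
\]
The middle sum is $O(\sum_l\bar\phi_ln_l|v_l|)$. Each higher order term of $\caL$ contains a velocity derivative, and so it only acts on the terms $\phi_le_l$. Those that also contain a position derivative contribute $O(\sigma^{-2}\sum_l\bar\phi_ln_l\jb{v_l})$. The others involve derivatives of $e$ of order at least three. These derivatives, as well as $\nabla e_l-v_l$, vanish if $e=\frac12|v|^2$. If $e=\eta$, they vanish unless $l$ is fast. Hence
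\begin{equation}\label{eq:LX}
\caL X_j[\phi,e]=-v_j\cdot\sum_l\nabla\phi_l\big(e_l+\tfrac12U_l\big)+O\Big(\sigma^{-2}\sum_l\bar\phi_l\jb{v_l}(e_l+n_l)\Big)+O\Big(\sum_{l\text{ fast}}|\phi_l|n_l|v_l|\Big),
\end{equation}
and the last term is absent if $e=\frac12|v|^2$. Taking $\phi=\rho$ and $\bar\phi=\rho/R$, we obtain
\begin{equation}\label{eq:Lx}
\caL x_j\preccurlyeq\varepsilon .
\end{equation}

\medskip\noindent\emph{Step 4: The correctors.}
Let
\[
Z_j=\sum_l\kappa_{jl}(\eta(v_l)+n_l),\qquad Y_j=\sum_l\zeta_l\,\kappa_{jl}\,|v_j-v_l| .
\]
We claim that
\begin{equation}\label{eq:Lc}
\caL\fc_j\leq-c\,\one_{|v_j|\geq4\lambda V}\;\varepsilon\frac{Z_j}{Z_0}-c\,R^{1/9}\frac{Y_j}{V^2}+CR^{c_*\delta}\varepsilon .
\end{equation}

Consider $\fc'_j$ first. Let $Z_j^i=\sum_l(\rho b'_i)(q_l-q_j)(\eta(v_l)+n_l)$, and let $\tilde Z_j^i$ be the same sum with $\frac12U_l$ in place of $n_l$. Then $\tilde Z_j^i\asymp Z_j^i\gtrsim Z_j$, by Lemma~\ref{lem:super}. We apply~\eqref{eq:LX} with $\phi=\rho b_i$, $\bar\phi=\rho b_i'+\lambda\rho/R$ and $e=\eta$. Note that $\eta(v)=0$ for $|v|\geq2V$, that $\sum_{l\text{ fast}}\rho_{jl}n_l|v_l|\preccurlyeq E^{3/2}/V$ by~\eqref{eq:apriori}, and that $VE/R\leq E^{3/2}/V$. Therefore
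\[
\caL X_j[\rho b_i,\eta]=-v_j^i\tilde Z_j^i+O(\sigma^{-2}VZ_j^i)+O(R^{c_*\delta}E^{3/2}/V).
\]
We multiply this by $\theta_i=\theta(v_j^i/\lambda V)$. Since $\theta_iv_j^i\geq\lambda V|\theta_i|$ and $\sigma^{-2}\leq\lambda^{1/10}$, the first term absorbs the second one, and together they are at most $-c|\theta_i|VZ_j$. If $|v_j|\geq4\lambda V$, then $|\theta_i|=1$ for some $i$.

In the remaining terms of $\caL(\theta_iX_j)$, a derivative in $v_j$ falls on $\theta_i$, which gains a factor $V^{-1}$. The coefficients of the terms of $\caL$ that contain a derivative in $v_j$ add up to at most $C(n_j+|v_j|+\sigma^{-2})\preccurlyeq E^{1/2}$. Moreover, $X_j[\rho b_i,\eta]$ and its derivatives are $\preccurlyeq E$. These terms are thus $\preccurlyeq E^{3/2}/V$. By~\eqref{eq:exponents}, $\caL\fc_j'$ is bounded above by the first and the last term of~\eqref{eq:Lc}.

Now consider the terms of $\fc''_j$ with a given $l$, which must be fast, and omit the prefactor $R^{1/9}V^{-2}$. We have $s\,\theta(s/E^{1/4})\geq\max\{0,|s|-2E^{1/4}\}$ and $\rho b_i'\gtrsim\kappa$. The transport part of $\caL$, acting on the $b_i$, therefore gives
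\[
-\zeta_l\sum_i(v_j^i-v_l^i)\,\theta\Big(\frac{v_j^i-v_l^i}{E^{1/4}}\Big)(\rho b_i')(q_l-q_j)\leq-c\,\zeta_l\kappa_{jl}|v_j-v_l|+CE^{1/4}\rho_{jl}.
\]
Acting on $\rho$, it gives a term $\preccurlyeq\rho_{jl}$. All other terms of $\caL$ that contribute contain a derivative in $v_j$ or $v_l$, which gains a factor $E^{-1/4}$. As above, their coefficients add up to $\preccurlyeq E^{1/2}$, so they contribute $\preccurlyeq E^{1/4}\rho_{jl}$. Summing over the fast $l$ and restoring the prefactor, the errors are $\preccurlyeq R^{1/9}E^{5/4}V^{-4}=\varepsilon$. This proves~\eqref{eq:Lc}.

\medskip\noindent\emph{Step 5: The energy of a single particle.}
The higher order terms of $\caL$ annihilate $y_j$, and so
\[
\caL y_j=-(\lambda V)^{-2}\sum_l\nabla w_{jl}\cdot v_l .
\]
Let $D_j=\partial\Theta_j/\partial y_j$, so that $|D_j|\lesssim\Theta_j$. If $|v_j|\leq4\lambda V$, then $y_j$ is bounded and $\Theta_j\lesssim\lambda^{-m}$. We claim that
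\begin{equation}\label{eq:Ly}
\sum_jD_j\,\caL y_j\;\preccurlyeq\;\sum_j\Theta_j\Big(\frac{Z_j^{3/4}+Y_j}{V^2}+\varepsilon\Big)+NE\lambda^{-m}.
\end{equation}
To see this, we decompose $1=(1-\zeta_l)+(1-\zeta_j)\zeta_l+\zeta_j\zeta_l$ in the sum over $j$ and $l$.

For the first part, the Cauchy-Schwarz inequality and $n_j^2\lesssim Z_j$ give
\[
\sum_l(1-\zeta_l)|\nabla w_{jl}||v_l|\lesssim n_j^{1/2}Z_j^{1/2}\lesssim Z_j^{3/4}.
\]
The second part only involves particles with $|v_j|\leq2V$, and it is covered by the last term of~\eqref{eq:Ly}. In the third part, we use $\nabla w_{lj}=-\nabla w_{jl}$ to write
\[
\sum_{j,l}\zeta_j\zeta_lD_j\nabla w_{jl}\cdot v_l=\frac12\sum_{j,l}\zeta_j\zeta_l\nabla w_{jl}\cdot\big(D_j(v_l-v_j)+(D_j-D_l)v_j\big).
\]
The function $(1+y^2)^m$ is convex and dominates a multiple of the modulus of each of its derivatives. Since $|\fc_j|\leq1$, it follows that $|D_j-D_l|\lesssim(\Theta_j+\Theta_l)(|y_j-y_l|+|\fc_j-\fc_l|)$. By~\eqref{eq:exponents} and~\eqref{eq:apriori},
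\[
V\big(|y_j-y_l|+|\fc_j-\fc_l|\big)\preccurlyeq|v_j-v_l|+E^{1/2}/V+VR^{-5/9}\preccurlyeq|v_j-v_l|+E^{1/4}.
\]
By symmetry in $j$ and $l$, the third part of $\sum_jD_j\caL y_j$ is thus $\preccurlyeq V^{-2}\sum_j\Theta_j(Y_j+E^{5/4}/V^2)$. Since $E^{5/4}/V^4\leq\varepsilon$, this proves~\eqref{eq:Ly}.

\medskip\noindent\emph{Step 6: Conclusion.}
We insert \eqref{eq:Xi}, \eqref{eq:Lx}, \eqref{eq:Lc} and~\eqref{eq:Ly} into~\eqref{eq:chain}. We also use that $n_j^{3/2}\lesssim Z_j^{3/4}$ and $Z_j^{3/4}/V^2=\varepsilon(Z_j/Z_0)^{3/4}$. On $\mathcal{O}$, this gives
\[
-\ep{\Psi}\caL\Phi\leq CR^{c_*\delta}\big(R^{-\beta}\Psi+NE\lambda^{-m}\big)+\sum_j\Theta_jI_j,
\]
where
\[
I_j=\varepsilon\Big(CR^{c_*\delta}\Big(\frac{Z_j}{Z_0}\Big)^{3/4}-c\,\one_{|v_j|\geq4\lambda V}\frac{Z_j}{Z_0}\Big)+\big(CR^{c_*\delta}-cR^{1/9}\big)\frac{Y_j}{V^2}.
\]
The last term is non-positive if $\delta$ is small. If $|v_j|\geq4\lambda V$, Young's inequality gives $I_j\lesssim R^{4c_*\delta}\varepsilon$. Otherwise $\Theta_j\lesssim\lambda^{-m}$, while $I_j\lesssim R^{c_*\delta}E$. Recall that $\Psi\ep{-\Psi}\leq1-\Phi$, and that $\caL\Phi=O(R^{-\infty})$ outside of $\mathcal{O}$. Hence there is a numerical constant $c_0$ such that, on the whole phase space and for large $R$,
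\[
-\caL\Phi\leq R^{c_0\delta-\beta}(1-\Phi)+R^{D+4}\lambda^{-m}+O(R^{-\infty}).
\]

We now choose $k$ so that $k\delta\geq2D+M+1$. By~\eqref{eq:derivatives}, the right hand side of~\eqref{eq:remainder} is then $O(R^{-M-1})$. We choose $m$ so that $20\delta m\geq D+M+5$. Since $\Op$ is positive, we obtain
\[
\iu[H,\Op(1-\Phi)]\leq R^{c_0\delta-\beta}\Op(1-\Phi)+CR^{-M-1}.
\]
This holds as a quadratic form on Schwartz functions, and hence on the domain of $H$. For $0\leq t\leq R^{\beta-c_0\delta}$, Gr\"onwall's inequality yields
\[
\ep{\iu tH}\Op(1-\Phi)\ep{-\iu tH}\leq C\big(\Op(1-\Phi)+R^{-M}\big).
\]
By~\eqref{eq:sandwich}, this implies the proposition. \qed

\begin{thebibliography}{99}

\bibitem{BDN} S.~Bachmann and G.~De~Nittis, \emph{Lieb-Robinson bounds in the continuum via localized frames}, arXiv:2406.15670.

\bibitem{BR} O.~Bratteli and D.~W.~Robinson, \emph{Operator Algebras and Quantum Statistical Mechanics 2}, 2nd ed., Springer, 1997.

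\bibitem{CMP} E.~Caglioti, C.~Marchioro and M.~Pulvirenti, \emph{Non-equilibrium dynamics of three-dimensional infinite particle systems}, Commun. Math. Phys. \textbf{215} (2000).

\bibitem{CMS} G.~Cavallaro, C.~Marchioro and C.~Spitoni, \emph{Dynamics of infinitely many particles mutually interacting in three dimensions via a bounded superstable long-range potential}, J. Stat. Phys. \textbf{120} (2005).

\bibitem{CKSTT} J.~Colliander, M.~Keel, G.~Staffilani, H.~Takaoka and T.~Tao, \emph{Global existence and scattering for rough solutions of a nonlinear Schr\"odinger equation on $\R^3$}, Comm. Pure Appl. Math. \textbf{57} (2004).

\bibitem{DN1} G.~De~Nittis, \emph{Interacting framework for the free magnetic dynamics}, arXiv:2611.25285.

\bibitem{DN2} G.~De~Nittis, \emph{Perturbed free magnetic dynamics}, arXiv:2612.14099.

\bibitem{Folland} G.~B.~Folland, \emph{Harmonic Analysis in Phase Space}, Princeton University Press, 1989.

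\bibitem{FD} J.~Fritz and R.~L.~Dobrushin, \emph{Non-equilibrium dynamics of two-dimensional infinite particle systems with a singular interaction}, Commun. Math. Phys. \textbf{57} (1977).

\bibitem{GNRS} M.~Gebert, B.~Nachtergaele, J.~Reschke and R.~Sims, \emph{Lieb-Robinson bounds and strongly continuous dynamics for a class of many-body fermion systems in $\R^d$}, Ann. Henri Poincar\'e \textbf{21} (2020).

\bibitem{HLS} B.~Hinrichs, M.~Lemm and O.~Siebert, \emph{On Lieb-Robinson bounds for a class of continuum fermions}, arXiv:2310.17736.

\bibitem{KVS} T.~Kuwahara, T.~V.~Vu and K.~Saito, \emph{Effective light cone and digital quantum simulation of interacting bosons}, Nat. Commun. \textbf{15} (2024).

\bibitem{LLS} M.~Lemm, H.~Lu and H.~P.~Singh, \emph{Lieb-Robinson bound for one-dimensional continuum fermions}, arXiv:2611.11655.

\bibitem{Lewin} M.~Lewin, \emph{Geometric methods for nonlinear many-body quantum systems}, J. Funct. Anal. \textbf{260} (2011).

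\bibitem{LR} E.~H.~Lieb and D.~W.~Robinson, \emph{The finite group velocity of quantum spin systems}, Commun. Math. Phys. \textbf{28} (1972).

\bibitem{NT} H.~Narnhofer and W.~Thirring, \emph{Quantum field theories with Galilei-invariant interactions}, Phys. Rev. Lett. \textbf{64} (1990).

\bibitem{Ruelle} D.~Ruelle, \emph{Superstable interactions in classical statistical mechanics}, Commun. Math. Phys. \textbf{18} (1970).

\bibitem{Sie1} O.~Siebert, \emph{On the thermodynamic limit of interacting fermions in the continuum}, arXiv:2409.10495.

\bibitem{Sie2} O.~Siebert, \emph{Discontinuity of continuum fermion dynamics}, arXiv:2609.34402.

\end{thebibliography}

\end{document}
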